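\documentclass{amsart}
\usepackage{mathtools, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Map}{\mathrm{Map}_\ast}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\bSP}{\mathbf{SP}^2}

\begin{document}

\title{The Barratt--Mahowald exponent conjecture in periodic homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use symmetric squares and the Kahn--Priddy theorem to prove the Barratt--Mahowald conjecture on the $2$-primary exponent of $S^{2n+1}$ in $v_h$-periodic homotopy at every height $h$. The conjectured exponent annihilates the Bousfield--Kuhn spectrum $\Phi_hS^{2n+1}$, and at each height it is optimal up to a factor independent of $n$. For ordinary homotopy groups, we show that the conjecture holds after a number of suspensions which does not depend on the stem. This lowers Selick's 1984 bound on the exponent of $S^{2n+1}$ by a factor which tends to infinity with $n$.
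\end{abstract}

\maketitle

\section{Introduction}

For $k\ge 1$, write $\varphi(k)$ for the number of integers $1\le i\le k$ congruent to $0,1,2$ or $4$ modulo $8$. Thus $\varphi(2n)=n$ if $n\equiv 0,3 \pmod 4$ and $\varphi(2n)=n+1$ if $n\equiv 1,2\pmod 4$. At an odd prime $p$, Cohen, Moore and Neisendorfer \cite{CMN, N} proved that $p^n$ annihilates the $p$-torsion in $\pi_\ast(S^{2n+1})$, and this is best possible by a theorem of Gray \cite{G}. The corresponding problem at the prime $2$ is the subject of a conjecture of Barratt and Mahowald (see \cite{S, CCourse}), which predicts that
\[ 2^{\varphi(2n)} \text{ annihilates the $2$-torsion in } \pi_\ast(S^{2n+1}). \]

James \cite{J} showed that, $2$-locally, $4\pi_\ast(S^{2n+1})$ lies in the image of the double suspension. Selick \cite{S} showed that $4$ can be replaced by $2$ when $n$ is even, and so obtained the upper bound $2^{\lceil 3n/2\rceil}$. This settles the conjecture for $S^3$ and $S^5$. Richter \cite{R} and Theriault \cite{Th} have since refined the underlying factorizations of power maps, but to our knowledge the bound itself has not been lowered. A different proof for $S^3$ comes from Cohen's decomposition \cite{C} of the fibre $\Omega^2S^5\{2\}$ of the squaring map. That method is confined to a few dimensions, since $\Omega^2S^{2n+1}\{2\}$ is atomic unless $2n+1=3,5,9$ or $17$ \cite{CCPS}. The last of these spaces was decomposed, after looping, by Amelotte \cite{Am}.

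The general evidence for the conjecture comes from real projective spaces. Toda \cite{T} proved that the stable identity map of $\RP^{2n}$ has order $2^{\varphi(2n)}$. Together with the work of Kahn and Priddy \cite{KP}, this gives the conjectured bound for the image of the torsion of $\pi_\ast(S^{2n+1})$ in the stable stems. Together with Mahowald's theorem \cite{M} that $S^{2n+1}$ and $\Sigma^{2n+1}\Sigma^\infty\RP^{2n}$ have the same $v_1$-periodic homotopy, it gives the conjecture at chromatic height one. At height $h$, the $v_h$-periodic homotopy groups of a space $X$ are recorded by the Bousfield--Kuhn spectrum $\Phi_hX$. For $h\ge2$, the spectrum $\Phi_hS^{2n+1}$ is no longer described by a projective space. It is assembled from $h+1$ layers of the Goodwillie tower \cite{AM}, and its Morava $E$-theory is studied in \cite{BR, Z}. Our main result is that the conjectured exponent nevertheless works at all heights.

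\begin{theorem} \label{main}
Localize at $2$. For all $h\ge1$ and $n\ge 1$, multiplication by $2^{\varphi(2n)}$ is nullhomotopic on $\Phi_hS^{2n+1}$.
\end{theorem}

\begin{corollary} \label{groups}
If $A$ is a finite complex of type $h\ge 1$ with a $v_h$ self-map $v$, then $2^{\varphi(2n)}$ annihilates $v^{-1}\pi_\ast(S^{2n+1};A)$.
\end{corollary}

The proof does not proceed by induction on the dimension of the sphere. We show that for \emph{every} based space $X$, the inclusion of $X$ in its symmetric square becomes nullhomotopic after applying $\Phi_h$. The theorem follows because the map of degree $2^{\varphi(2n)}$ on $S^{2n+1}$ extends over the symmetric square. The same idea proves the conjecture for every element of $\pi_\ast(S^{2n+1})$ which has a stable class of positive stem as a composition factor (Proposition \ref{composites}).

In Section 3 we turn to arbitrary elements of $\pi_\ast(S^{2n+1})$. We do not prove the full conjecture, but we show that a counterexample could survive only a bounded number of suspensions, however large its stem.

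\begin{theorem} \label{suspension}
If $\alpha\in\pi_\ast(S^{2n+1})$ is a $2$-primary torsion class, then $2^{\varphi(2n)}\alpha$ suspends to zero on the sphere of dimension $3^{\lceil n/2\rceil}(2n+1)$.
\end{theorem}

The argument also shows that Selick's bound is not sharp for any odd sphere of dimension at least $21$.

\begin{theorem} \label{improve}
If $r\ge 0$ and $2n+1\ge 3^r(4r+3)$, then $2^{\lceil 3n/2\rceil-r}$ annihilates the $2$-torsion in $\pi_\ast(S^{2n+1})$.
\end{theorem}

The gain is a factor of order $(n/\log n)^{\log_32}$, so the coefficient $3/2$ is unchanged. Finally, in Section 4 we show that Theorem \ref{main} gives the correct rate of growth at each height separately.

\begin{theorem} \label{lower}
The identity map of $\Phi_1S^{2n+1}$ has order exactly $2^{\varphi(2n)}$. For each $h\ge1$ there is a constant $b$ such that the identity map of $\Phi_hS^{2n+1}$ has order at least $2^{n-b}$ for all $n$.
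\end{theorem}

The first sentence of Theorem \ref{lower} is a known consequence of \cite{Ad, M, T} and is included for comparison.

\section{The exponent of $\Phi_hS^{2n+1}$}

From now on all homotopy classes and homotopy groups are localized at $2$. We begin by recalling the two classical tools used in the proof of Theorem \ref{main}.

Let $T(h)$ be the telescope of a $v_h$ self-map of a finite spectrum of type $h\ge1$, and let $F(-,-)$ denote the function spectrum. The Bousfield--Kuhn functor $\Phi_h$ takes based spaces to $T(h)$-local spectra and has the following properties (see \cite{KGuide}).
\begin{enumerate}[label=(\roman*)]
\item There is a natural equivalence $\Phi_h\Map(A,X)\simeq F(A,\Phi_hX)$ for finite complexes $A$.
\item There is a natural equivalence $\Phi_h\Omega^\infty Y\simeq L_{T(h)}Y$ for spectra $Y$.
\item If $v$ is a $v_h$ self-map of a finite complex $A$ of type $h$, then $v^{-1}\pi_\ast(X;A)\cong\pi_\ast F(A,\Phi_hX)$.
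\item $\Phi_hX$ is unchanged when $X$ is replaced by a connected cover.
\end{enumerate}

Let $SP^2X=(X\times X)/\Sigma_2$ be the symmetric square and let $i:X\to SP^2X$ be the natural inclusion $x\mapsto\{x,\ast\}$. There are natural maps
\[ \epsilon: A\wedge SP^2X\longrightarrow SP^2(A\wedge X),\qquad a\wedge\{x,y\}\longmapsto\{a\wedge x,a\wedge y\}. \]
These make the spaces $SP^2S^k$ into a spectrum $\bSP$, and the inclusions $i$ define a map $u:\mathbb{S}\to\bSP$ from the sphere spectrum. By James, Thomas, Toda and Whitehead \cite{JTTW}, there are homotopy cofibrations
\begin{equation} \label{cofibration}
\Sigma^k\RP^{k-1}\xrightarrow{\ \lambda_k\ } S^k\xrightarrow{\ i\ } SP^2S^k,
\end{equation}
and in the limit a cofibration of spectra $\Sigma^\infty\RP^\infty\xrightarrow{\lambda}\mathbb{S}\xrightarrow{u}\bSP$. In particular, $\pi_{k+s}(SP^2S^k)\cong\pi_s(\bSP)$ for $s\le k-2$. We use the Kahn--Priddy theorem in the following form.

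\begin{theorem}[\cite{KP}; see also \cite{KWhitehead}] \label{KahnPriddy}
The map $\Omega^\infty\lambda:Q\RP^\infty\to Q_0S^0$ has a $2$-local right homotopy inverse.
\end{theorem}

As Kuhn observed (see \cite{KTate}), applying $\Phi_h$ shows that $L_{T(h)}\lambda$ has a right homotopy inverse as a map of spectra. Equivalently, $L_{T(h)}u$ is nullhomotopic. The next result transports this statement from the sphere spectrum to all spaces.

\begin{theorem} \label{null}
For every based space $X$ and every $h\ge1$, the map $\Phi_h(i):\Phi_hX\to\Phi_hSP^2X$ is nullhomotopic.
\end{theorem}

\begin{proof}
Put $Y=SP^2X$. Applying the symmetric square to maps out of $S^k$ gives based maps
\[ a_k:\Omega^kX\longrightarrow\Map(SP^2S^k,Y),\qquad f\longmapsto SP^2f. \]
Restriction along $i:S^k\to SP^2S^k$ carries $a_k$ to $\Omega^ki$. Restriction along $\epsilon:S^1\wedge SP^2S^k\to SP^2S^{k+1}$ carries $a_{k+1}$ to $\Omega a_k$, since both send $f$ to the map $t\wedge\{x,y\}\mapsto\{f(t\wedge x),f(t\wedge y)\}$.

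Let $Z_k=\Sigma^{-k}\Sigma^\infty SP^2S^k$, so that $\bSP$ is the homotopy colimit of the $Z_k$. By property (i), $\Sigma^k\Phi_h(a_k)$ is a map
\[ \Phi_hX\longrightarrow F(Z_k,\Phi_hY). \]
By the previous paragraph, these maps are lifts of $\Phi_h(i)$ and are compatible up to homotopy as $k$ varies. The Milnor exact sequence therefore gives a map to the homotopy limit, and hence a factorization of $\Phi_h(i)$ as
\[ \Phi_hX\longrightarrow F(\bSP,\Phi_hY)\xrightarrow{\ u^\ast\ }F(\mathbb{S},\Phi_hY)=\Phi_hY. \]
Since $\Phi_hY$ is $T(h)$-local, $u^\ast$ may be identified with $(L_{T(h)}u)^\ast$, which is nullhomotopic.
\end{proof}

Let $[q]$ denote the self-map of degree $q$ of a sphere. The remaining two lemmas are classical. We include their proofs because the exact power of $2$ matters.

\begin{lemma}[cf.\ \cite{CCourse}] \label{degree}
Let $m\ge3$ be odd and let $a\ge2$. Then $[2^a]\circ f=2^af$ for every based CW complex $K$ and every $f\in[\Sigma^2K,S^m]$. Consequently $\Phi_h[2^a]$ is multiplication by $2^a$.
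\end{lemma}

\begin{proof}
Let $w=[\iota_m,\iota_m]$. Since $m$ is odd, $2w=0$ and all Whitehead products of three or more copies of $\iota_m$ vanish. The Hilton--Milnor theorem then gives
\[ [2]\circ f=2f+w\circ H(f) \]
for some $H(f)\in[\Sigma^2K,S^{2m-1}]$. Applying the same formula to a class $g\in[\Sigma^2K,S^{2m-1}]$ and composing with $w$, we find that
\[ 0=w\circ[2]\circ g=2(w\circ g)+[w,w]\circ H(g)=2(w\circ g). \]
Hence $[2]\circ 2f=4f$. As $[2]\circ w=4w=0$, it follows that $[4]\circ f=4f$, and then by induction that $[2^a]\circ f=2^af$. Taking $f$ to be the evaluation map shows that $\Omega^2[2^a]$ is homotopic to the $2^a$-th power map on $\Omega^2S^m$. The last assertion now follows from property (i).
\end{proof}

\begin{lemma}[cf.\ \cite{JTTW}] \label{extend}
The map $[2^{\varphi(2n)}]$ on $S^{2n+1}$ extends to a map $\mu:SP^2S^{2n+1}\to S^{2n+1}$.
\end{lemma}

\begin{proof}
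Put $q=2^{\varphi(2n)}$. By \cite[Corollary 3 to Theorem 4.3]{T}, the stable identity map of $\RP^{2n}$ has order $q$. The complex $\Sigma^{2n+1}\RP^{2n}$ is $(2n+1)$-connected and has dimension $4n+1$, so its self-maps are in the stable range. Thus $q\lambda_{2n+1}=0$, and $[q]\circ\lambda_{2n+1}=0$ by Lemma \ref{degree}. The extension exists by \eqref{cofibration}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{groups}]
By Lemmas \ref{degree} and \ref{extend}, multiplication by $2^{\varphi(2n)}$ on $\Phi_hS^{2n+1}$ is the composite
\[ \Phi_hS^{2n+1}\xrightarrow{\ \Phi_h(i)\ }\Phi_hSP^2S^{2n+1}\xrightarrow{\ \Phi_h(\mu)\ }\Phi_hS^{2n+1}. \]
The first map is nullhomotopic by Theorem \ref{null}. The corollary follows from property (iii).
\end{proof}

The symmetric square also gives information before any self-map is inverted. Part (b) below is a uniform version of Corollary \ref{groups}.

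\begin{proposition} \label{composites}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $\gamma\in\pi_{k+s}(S^k)$ with $0<s\le k-2$. Then $2^{\varphi(2n)}$ annihilates every composite
\[ S^t\longrightarrow S^{k+s}\xrightarrow{\ \gamma\ }S^k\longrightarrow S^{2n+1}. \]
\item Let $v:\Sigma^dA\to A$ be a self-map of a finite complex, with $d>0$. There is an integer $N\ge2$, depending only on $v$, such that $2^{\varphi(2n)}(\alpha\circ\Sigma^tv^N)=0$ for all $n\ge1$, $t\ge0$ and $\alpha:\Sigma^tA\to S^{2n+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $g:\Sigma^2K\to B$ becomes nullhomotopic in $SP^2B$. Then for any $\alpha:B\to S^{2n+1}$, Lemmas \ref{degree} and \ref{extend} give
\[ 2^{\varphi(2n)}(\alpha\circ g)=\mu\circ i\circ\alpha\circ g=\mu\circ SP^2\alpha\circ i\circ g=0. \]
By naturality of $i$, the condition $i\circ g=0$ is preserved by composition on either side. In (a), we have $i\circ\gamma=0$ because $u$ is zero on $\pi_s$ by Theorem \ref{KahnPriddy}.

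For (b), let $DA$ be the Spanier--Whitehead dual of $A$. Choose $M$ so large that $\Sigma^{Md}A\wedge DA$ is the suspension spectrum of a connected complex. By Theorem \ref{KahnPriddy}, the map $\Sigma^{Md}A\wedge DA\to\mathbb{S}$ adjoint to $v^M$ lifts through $\lambda$. Hence the stable map $\Sigma^{Md}A\to A\to A\wedge\bSP$ is null. Since $A$ is finite, there is a $k_0\ge1$ such that the corresponding map of spaces $\Sigma^{Md}A\wedge S^k\to A\wedge SP^2S^k$ is nullhomotopic for all $k\ge k_0$. Composing with $\epsilon$ gives $i\circ\Sigma^kv^M=0$ for these $k$. We may therefore take $N=M+k_0$.
\end{proof}

\begin{remark}
The full conjecture would follow if $i:S^{2n+1}\to SP^2S^{2n+1}$ were zero on $\pi_t$ for all $t>2n+1$. This is an unstable form of the Kahn--Priddy theorem, and we do not know whether it holds in general. Results of this kind for $S^3$ were obtained by Cohen \cite{C} and, at odd primes, by Beben and Theriault \cite{BT}.
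\end{remark}

\section{Iterated suspensions and Selick's bound}

Theorems \ref{suspension} and \ref{improve} come from an operation which divides suitable classes by $2$ at the cost of tripling the dimension of the sphere. We write $E^k$ for the $k$-fold suspension.

\begin{proposition} \label{half}
For $\ell\ge3$ and $s\ge1$ there is a homomorphism $\Lambda:\pi_{s+\ell}(S^\ell)\to\pi_{s+3\ell}(S^{3\ell})$ such that
\[ 2^{\varphi(2n)}\bigl(E^{2\ell}\alpha-2\Lambda(\alpha)\bigr)=0 \]
whenever $3\le 2n+1\le\ell$ and $\alpha$ desuspends to $S^{2n+1}$.
\end{proposition}

The construction compares $f\wedge f$ with $f\wedge1$. This is the geometric Hopf invariant of Crabb and Ranicki \cite{Cr, CR}. Stably, the comparison underlies Segal's proof \cite{Se} of the Kahn--Priddy theorem (see also \cite{Ba}). What we add is control of the spheres on which the resulting identity holds.

Let $V=\mathbb{R}^\ell$, with one-point compactification $S^V$, unit sphere $S(V)$ and projective space $P(V)$. All compactifications are based at infinity, and $S^1=\mathbb{R}\cup\{\infty\}$. For a based map $f:S^V\to S^V$, define a self-map of $S^V\wedge S^V$ by
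\[ f^{(2)}(x,y)=\left(\frac{f(x+y)+f(x-y)}2,\ \frac{f(x+y)-f(x-y)}2\right). \]
This is $f\wedge f$ after a linear change of coordinates, and it agrees with $f\wedge1$ when $y=0$. Put $\Theta=S^V\wedge S^1\wedge S(V)_+$ and define $\theta(f):\Theta\to S^V\wedge S^V$ by
\[
\theta(f)(x,r,v)=\begin{cases} f^{(2)}(x,|r|v) & \text{if } r\le0,\\ (f(x),|r|v) & \text{if } r\ge0.\end{cases}
\]
Replacing $v$ by $-v$ changes the sign of the second coordinate of $\theta(f)(x,r,v)$.

The Stiefel manifold of linear isometries $V\to\mathbb{R}^{2\ell}=V\oplus\mathbb{R}^\ell$ is $(\ell-1)$-connected. We can therefore choose a continuous family of isometries $j_v$, for $v\in S(V)$, with $j_{-v}=-j_v$. Let $\nu$ be the $\ell$-plane bundle over $P(V)$ whose fibre at $[v]$ is the orthogonal complement of $j_v(V)$. Write $P(V)^\nu$ for its Thom space and set
\[ T=S^V\wedge S^1\wedge P(V)^\nu. \]
Define $\xi(f):T\to S^V\wedge S^{2\ell}=S^{3\ell}$ by
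\[ \xi(f)(x,r,[v],z)=(x',\,j_v(y')+z),\qquad\text{where }(x',y')=\theta(f)(x,r,v). \]
The right side is unchanged when $v$ is replaced by $-v$, so this is well defined.

The assignments $\theta$ and $\xi$ are continuous in $f$ and take the constant map to the constant map. A class $\alpha\in\pi_{s+\ell}(S^\ell)=\pi_s(\Omega^\ell S^\ell)$ thus determines homotopy classes
\[ \theta(\alpha):S^s\wedge\Theta\longrightarrow S^{2\ell},\qquad \xi(\alpha):S^s\wedge T\longrightarrow S^{3\ell}. \]
For $g\in\pi_{3\ell}(T)$, put $\langle\alpha,g\rangle=\xi(\alpha)\circ(1\wedge g)\in\pi_{s+3\ell}(S^{3\ell})$. This pairing is additive in each variable.

The images $j_v(V)$ form a bundle isomorphic to $\ell$ copies of the canonical line bundle, so $\nu$ is a stable normal bundle of $P(V)$. By Atiyah duality, $T$ is stably equivalent to $\Sigma^{3\ell}D(P(V)_+)$. As $T$ is $2\ell$-connected, $\pi_{3\ell}(T)$ is the stable cohomotopy group $\pi^0(P(V)_+)$, and the Hurewicz homomorphism
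\[ \deg:\pi_{3\ell}(T)\longrightarrow H_{3\ell}(T)\cong H^0(P(V))=\mathbb{Z}_{(2)} \]
is onto.

\begin{lemma} \label{two}
There is a class $d\in\pi_{3\ell}(T)$ of degree $\pm2$ such that $\langle\alpha,d\rangle=E^{2\ell}\alpha$ for all $\alpha\in\pi_{s+\ell}(S^\ell)$ with $s\ge1$.
\end{lemma}

\begin{proof}
Let $B$ be the union of two copies of $S^V$ along $\{0,\infty\}$, and let $\iota_1,\iota_2:S^{2\ell}\to S^V\wedge B$ be the two inclusions. Define $\delta:\Theta\to S^V\wedge B$ by sending $(x,r,v)$ to $(x,|r|v)$, taken in the first copy if $r\le0$ and in the second if $r\ge0$. Then $\theta(f)=G(f)\circ\delta$, where $G(f)$ is $f^{(2)}$ on the first copy and $f\wedge1$ on the second.

We have $\Theta\simeq S^{\ell+1}\vee S^{2\ell}$ and $S^V\wedge B\simeq S^{\ell+1}\vee S^{2\ell}\vee S^{2\ell}$. The map $\delta$ is an isomorphism on $H_{\ell+1}$ and takes a generator of $H_{2\ell}$ to the class of $\iota_2-\iota_1$. Hence $(\delta,\iota_1):\Theta\vee S^{2\ell}\to S^V\wedge B$ is a homotopy equivalence, and
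\[ \iota_2=\delta\circ d_0+k\iota_1 \]
for some $d_0\in\pi_{2\ell}(\Theta)$ and some scalar $k$. The composite of $\delta$ with the fold map $S^V\wedge B\to S^{2\ell}$ depends on $r$ only through $|r|\in[0,\infty]$, so it is nullhomotopic. It follows that $k=1$ and that $d_0$ generates $H_{2\ell}(\Theta)$.

Now $G(\alpha)\circ(1\wedge\iota_2)=E^\ell\alpha$. On the other hand $G(\alpha)\circ(1\wedge\iota_1)=0$, because $t\mapsto\alpha(t)\wedge\alpha(t)$ factors through the reduced diagonal $S^s\to S^s\wedge S^s$. Therefore
\begin{equation} \label{underlying}
\theta(\alpha)\circ(1\wedge d_0)=E^\ell\alpha.
\end{equation}

The map $v\mapsto j_v$ from $S(V)$ to the Stiefel manifold is nullhomotopic by connectivity. It therefore lifts to a nullhomotopic map $v\mapsto J_v\in SO(V\oplus\mathbb{R}^\ell)$ with $J_v|_V=j_v$. Define
\[ p:\Theta\wedge S^\ell\longrightarrow T,\qquad p(x,r,v,z)=(x,r,[v],J_v(0,z)). \]
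Away from the base points, $p$ is a double covering of connected orientable $3\ell$-manifolds, so it has degree $\pm2$. Moreover,
\[ \xi(f)\,p(x,r,v,z)=(x',J_v(y',z)). \]
Deforming $J$ to the constant map at the identity shows that $\xi(\alpha)\circ(1\wedge p)=E^\ell\theta(\alpha)$. By \eqref{underlying}, the class $d=p\circ E^\ell d_0$ has the required properties.
\end{proof}

\begin{lemma} \label{zero}
If $\alpha\in\pi_{s+\ell}(S^\ell)$ desuspends to $S^{2n+1}$ and $g\in\pi_{3\ell}(T)$ has degree zero, then $2^{\varphi(2n)}\langle\alpha,g\rangle=0$.
\end{lemma}

\begin{proof}
Write $V=U\oplus W$ with $\dim U=2n+1$, and represent $\alpha$ by a family of maps of the form $f=f_0\wedge1_{S^W}$. For $v\in S(W)$ we have $f(x\pm rv)=f(x)\pm rv$, and so $\theta(f)(x,r,v)=(f(x),|r|v)$ for all $r$. Thus the restriction of $\xi(\alpha)$ to the part of $T$ lying over $P(W)$ factors through the contractible space $S^s\wedge S^V\wedge[0,\infty]\wedge P(W)^\nu$. It follows that $\xi(\alpha)$ factors up to homotopy through $S^s\wedge T'$, where
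\[ T'=S^V\wedge S^1\wedge\bigl(P(V)^\nu/P(W)^\nu\bigr). \]

The complement of $P(W)$ in $P(V)$ is the total space of the normal bundle of $P(U)$. Hence $T'$ is the Thom space of a stable normal bundle of $P(U)=\RP^{2n}$, and it is stably equivalent to $\Sigma^{3\ell}D(\RP^{2n}_+)$. Since $T'$ is $2\ell$-connected, $\pi_{3\ell}(T')\cong\pi^0(\RP^{2n}_+)$. The image of $g$ in this group has trivial Hurewicz image, so it lies in the reduced stable cohomotopy group of $\RP^{2n}$. That group is annihilated by $2^{\varphi(2n)}$ by Toda's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
Choose $c\in\pi_{3\ell}(T)$ with $\deg d=2\deg c$, and put $\Lambda(\alpha)=\langle\alpha,c\rangle$. By Lemma \ref{two}, $E^{2\ell}\alpha-2\Lambda(\alpha)=\langle\alpha,d-2c\rangle$. Now apply Lemma \ref{zero}.
\end{proof}

\begin{corollary} \label{iterate}
Let $\alpha\in\pi_t(S^{2n+1})$ with $t>2n+1$. Suppose that $2^{a+r}\alpha=0$, where $a\ge\varphi(2n)$ and $r\ge0$. Then $2^a\alpha$ suspends to zero on the sphere of dimension $3^r(2n+1)$.
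\end{corollary}

\begin{proof}
Let $\beta$ be the suspension of $\alpha$ to $S^\ell$. If $2^{e+1}\beta=0$ and $e\ge\varphi(2n)$, then Proposition \ref{half} gives
\[ 2^eE^{2\ell}\beta=2^{e+1}\Lambda(\beta)=\Lambda(2^{e+1}\beta)=0. \]
Apply this with $\ell=3^i(2n+1)$ and $e=a+r-1-i$ for $i=0,\dots,r-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suspension}]
By Selick's bound, $2^{\lceil3n/2\rceil}\alpha=0$. Since $\lceil3n/2\rceil\le\varphi(2n)+\lceil n/2\rceil$, Corollary \ref{iterate} applies with $a=\varphi(2n)$ and $r=\lceil n/2\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{improve}]
Put $k=2r+1$, so that $k\le n$, $\lceil3k/2\rceil=3r+2$ and $\varphi(2k)\le2r+2$. Let $\alpha\in\pi_\ast(S^{2n+1})$ have positive stem. Repeated use of the desuspension theorems of James and Selick stated in the introduction gives
\[ 2^{\lceil3n/2\rceil-(3r+2)}\alpha=E^{2(n-k)}\beta \]
for some $\beta\in\pi_\ast(S^{2k+1})$, and $2^{3r+2}\beta=0$ by Selick's bound. By Corollary \ref{iterate}, $2^{2r+2}\beta$ suspends to zero on the sphere of dimension $3^r(4r+3)$, and hence on $S^{2n+1}$. Multiplying the displayed equation by $2^{2r+2}$ gives $2^{\lceil3n/2\rceil-r}\alpha=0$.
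\end{proof}

\section{A lower bound at every height}

In this section we detect the order of $\Phi_hS^{2n+1}$ in Morava $E$-theory. Fix $h$ and put $X_n=\Sigma^{-2n-1}\Phi_hS^{2n+1}$. The double suspension gives maps $X_n\to X_{n+1}$, and $X_0\simeq\ast$.

Let $\bar\rho$ be the reduced real regular representation of $V_j=(\mathbb{Z}/2)^j$. Let $L(j)_m$ be the summand of the Thom spectrum $(BV_j)^{m\bar\rho}$ cut out by the Steinberg idempotent of $GL(V_j)$. By Arone--Mahowald \cite{AM} and Arone--Dwyer \cite{AD}, the Goodwillie tower gives a finite filtration of $X_n$ with layers
\[ \Sigma^{-j}L_{T(h)}L(j)_{2n+1},\qquad 0\le j\le h. \]
The double suspension preserves this filtration, and on layers it is induced by the inclusion $(2n+1)\bar\rho\subset(2n+3)\bar\rho$. See \cite{Be, BR, KGuide} for these formulations.

Let $E$ be a Morava $E$-theory of height $h$ at the prime $2$, and write $E^\vee_\ast Y=\pi_\ast L_{K(h)}(E\wedge Y)$. The spectrum $L(j)_1$ is a summand of $\Sigma^\infty (BV_j)_+$ \cite{MP, AD}, so $E_\ast^\vee L(j)_1$ is finitely generated, free and concentrated in even degrees. The Thom isomorphism identifies it with $E_\ast^\vee L(j)_{2n+1}$. Under this identification the double suspension acts by the Euler class $e$ of $\bar\rho\otimes\mathbb{C}$.

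Let $R$ be the completion of the localization of $E_0$ at the prime ideal $(2)$. It is a complete discrete valuation ring with uniformizer $2$, and it is flat over $E_0$. Let $K$ be its field of fractions. Then $e$ is an endomorphism of the finitely generated free $R$-module
\[ C=\bigoplus_{j=0}^hR\otimes_{E_0}E_0^\vee L(j)_1. \]

\begin{lemma} \label{eigenvalues}
Every eigenvalue of $e$ on $C$ has valuation $0$ or $1$. The number of eigenvalues of valuation $1$, counted with multiplicity, is odd.
\end{lemma}

\begin{proof}
We may compute in $E$-cohomology, with scalars extended to an algebraic closure $\overline K$. By the character theory of Hopkins, Kuhn and Ravenel \cite{HKR}, the cohomology of $(BV_j)^{\bar\rho}$ becomes a sum over homomorphisms $f:\mathbb{Z}_2^h\to V_j$. If $f$ has image $A$, its summand consists of the $V_j$-invariants in the reduced cohomology of the sphere of the reduced regular representation of $V_j/A$.

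If $A$ has codimension one, then $V_j$ reverses the orientation of this sphere and the summand is zero. Suppose that $A$ has codimension at least two. The stabilizer of $f$ in $GL(V_j)$ is $\mathrm{Hom}(V_j/A,A)\rtimes GL(V_j/A)$, and it acts on the summand through a one-dimensional character of $GL(V_j/A)$. The $\mathrm{Hom}(V_j/A,A)$-invariants of the Steinberg representation are a sum of copies of the Steinberg representation of $GL(V_j/A)$, which is irreducible of dimension greater than one. By Frobenius reciprocity, these $f$ do not contribute to $L(j)_1$ either.

The surjective $f$ are permuted freely by $GL(V_j)$. Their orbits correspond to the subgroups $H$ of rank $j$ in the group of $2$-torsion points of the formal group of $E$ over $\overline K$. Each orbit contributes a subspace of dimension $2^{j(j-1)/2}$ to the Steinberg summand. On this subspace $e$ acts by the product of the coordinates of the nonzero points of $H$.

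These coordinates are roots of the Weierstrass polynomial of $[2](x)/x$, where $[2](x)$ is the $2$-series. The constant coefficient of this polynomial is $2$ times a unit, and its linear coefficient is a unit in $R$ because $v_1$ is. Hence exactly one root has valuation $1$ and the others have valuation $0$. The eigenvalue attached to $H$ therefore has valuation $1$ if $H$ contains this distinguished point, and valuation $0$ otherwise. There is one eigenvalue of valuation $1$ with $j=1$, there are none with $j=0$, and all multiplicities with $j\ge2$ are even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Mahowald's theorem \cite{M} gives $\Phi_1S^{2n+1}\simeq L_{K(1)}\Sigma^{2n+1}\Sigma^\infty\RP^{2n}$ (see \cite{KGuide}). Since $2$-complete $KO$ is $K(1)$-local and $\widetilde{KO}(\RP^{2n})\cong\mathbb{Z}/2^{\varphi(2n)}$ by \cite{Ad}, the bound of Theorem \ref{main} is attained when $h=1$.

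For general $h$, filter $X_n$ as the cofibre of the filtered map $X_0\to X_n$. This gives spectral sequences $\mathcal{E}_r(n)$, natural in $n$, which converge to $R\otimes_{E_0}E^\vee_\ast X_n$ after at most $h+1$ pages. We use periodicity to grade them modulo $2$, and regard each page as a single differential $R$-module. Since $e$ is injective,
\[ \mathcal{E}_1(n)=e^{-n}C/C\subset (K\otimes_R C)/C, \]
and the maps $\mathcal{E}_1(n)\to\mathcal{E}_1(n+1)$ are the inclusions. Let $\mathcal{E}_r(\infty)$ be the colimit over $n$.

By Lemma \ref{eigenvalues} and Hensel's lemma, there is an $e$-invariant splitting $C=C'\oplus C''$ such that $e$ is invertible on $C''$, the rank $c$ of $C'$ is odd, and all eigenvalues of $e/2$ on $K\otimes_RC'$ are units. By the Cayley--Hamilton theorem, the positive and negative powers of $e/2$ on $K\otimes_RC'$ have bounded denominators. In particular,
\[ \mathcal{E}_1(\infty)=(K\otimes_RC')/C'\cong(K/R)^c. \]

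We now work in the abelian category of sequences of $R$-modules indexed by $n$, modulo those sequences which are annihilated by a fixed power of $2$. For an artinian $R$-module $D$, let $\tau D$ be the sequence whose $n$-th term is the kernel of $2^n$ on $D$. The functor $\tau$ is exact, because the length of $D/2^nD$ is bounded independently of $n$. The bound on denominators says that the natural maps $\mathcal{E}_1(n)\to\mathcal{E}_1(\infty)$ identify the sequence $(\mathcal{E}_1(n))_n$ with $\tau\mathcal{E}_1(\infty)$. These maps commute with differentials. By exactness and induction on $r$, they therefore identify $(\mathcal{E}_r(n))_n$ with $\tau\mathcal{E}_r(\infty)$ on every page, including the last.

Passing to the homology of an artinian differential module preserves the parity of the number of summands $K/R$. Since $c$ is odd, the last page of $\mathcal{E}(\infty)$ contains a copy of $K/R$. It follows that there is a constant $b$ such that the last page of $\mathcal{E}(n)$ contains an element of order at least $2^{n-b}$ for every $n$. This page is an associated graded module of $R\otimes_{E_0}E^\vee_\ast X_n$, so the identity map of $X_n$ has order at least $2^{n-b}$.
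\end{proof}

\end{document}
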